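\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{result}[theorem]{Result}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\ind}{\mathbf 1}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Var}{\operatorname{Var}}
\renewcommand{\phi}{\varphi}

\title[Fluctuations and crystallization in lattice Coulomb gases]{Gaussian fluctuations and crystallization in one-dimensional lattice Coulomb gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
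We prove a central limit theorem for the Coulomb gas on the integers with interaction $\prod|x_i-x_j|^\beta$, for every $\beta>0$ and general off-critical potentials with one band. The covariance is that of the continuous $\beta$-ensembles. For general potentials, such a theorem was known at $\beta=2$ and for a Gamma-function deformation of the model that satisfies loop equations. As a consequence, Kerov's central limit theorem extends to the Poissonized $\beta$-Plancherel measures for all $\beta>0$.

The proof uses no integrable structure and allows short-range perturbations of the interaction. It rests on an asymptotic symmetry attached to the points where the equilibrium density is rational. We also show that the lattice is not always invisible: at constant density $1/2$ and large $\beta$, the gas crystallizes and the random matrix variance formula fails.
\end{abstract}
\maketitle

\section{Introduction}

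A \emph{lattice Coulomb gas} at inverse temperature $\beta>0$ is a random set of points $x_1<\dots<x_n$ in $\Z$, or in a translate of $\Z$, with probability proportional to
\begin{equation}\label{eq:gas}
\prod_{i<j}(x_j-x_i)^\beta\prod_i e^{-V(x_i)}.
\end{equation}
For $\beta=2$ these are the discrete orthogonal polynomial ensembles, which describe random tilings, last passage percolation and longest increasing subsequences. For general $\beta$ they give rise to the $\beta$-Plancherel measures on Young diagrams.

Baslingker, Krishnapur and Madiman \cite{BKM} showed that \eqref{eq:gas} is log-concave in a discrete sense when $V$ is convex. They deduced that each row of a Poissonized $\beta$-Plancherel diagram has a log-concave length. The conjecture of Chen \cite{Che08} that motivated them concerns $\beta=2$, and has since been proved by Xia \cite{Xia26} for large sizes and by Li \cite{Li26} for all sizes. In this article we turn to the fluctuations of these measures for general $\beta$.

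The law of large numbers for \eqref{eq:gas} holds for all $\beta$ \cite{Joh00,Fer08}. For the gas on the real line, Johansson \cite{Joh98} proved the next result in line: smooth linear statistics are asymptotically Gaussian, with a variance that depends on the potential only through the endpoints of the support. His proof uses loop equations, which come from integration by parts and are not available on a lattice. At $\beta=2$ one can use determinants instead (see \cite{BD17}).

Borodin, Gorin and Guionnet \cite{BGG17} discuss this difficulty and get around it by changing the model. They replace $x^\beta$ by $\frac{\Gamma(x+1)\Gamma(x+\theta)}{\Gamma(x)\Gamma(x+1-\theta)}$, where $\theta=\beta/2$, and put the $i$-th particle on $\Z+\theta i$. The new model satisfies Nekrasov's equations, and its fluctuations are now understood in great detail \cite{BGG17,GH19,BoGG26}. It agrees with \eqref{eq:gas} only when $\beta=2$. To our knowledge, the central limit theorem for \eqref{eq:gas} with general $\beta$ has remained open. We prove the following.
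\begin{enumerate}
\item Johansson's theorem holds for \eqref{eq:gas} for every $\beta>0$, under the usual one-band and off-criticality conditions. It survives short-range changes of the interaction, so it does not depend on any exact identity.
\item Kerov's central limit theorem holds for the measures on Young diagrams studied in \cite{BKM}, for every $\beta>0$.
\item The gas on a discrete circle with density $1/2$ has long-range order when $\beta$ is large, and the random matrix formula for the variance is then false. Thus a proof of (1) has to use the fact that the equilibrium density varies.
\end{enumerate}

\section{Results}

\subsection{Kerov's theorem for \texorpdfstring{$\beta$}{beta}-Plancherel measures}

For a partition $\lambda$, let $d_\lambda$ be the number of standard tableaux of shape $\lambda$. Following \cite{BKM}, define a probability measure on all partitions by
\[
M^{(\alpha,\beta)}(\lambda)\ \propto\ \alpha^{|\lambda|}\left(\frac{d_\lambda}{|\lambda|!}\right)^{\beta},\qquad \alpha,\beta>0.
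\]
Conditionally on $|\lambda|$ it is proportional to $d_\lambda^\beta$, and for $\beta=2$ it is the Poissonized Plancherel measure. Put $\tau=\alpha^{1/\beta}$. With the Chebyshev polynomials $T_k(\cos\vartheta)=\cos k\vartheta$, let
\[
p_k(\lambda)=\sum_{i\ge1}\left[T_k\Big(\frac{\lambda_i-i+\frac12}{2\tau}\Big)-T_k\Big(\frac{-i+\frac12}{2\tau}\Big)\right].
\]
These are the Fourier coefficients of the profile of $\lambda$, up to normalization.

\begin{theorem}\label{thm:kerov}
Fix $\beta>0$ and let $\alpha\to\infty$. Under $M^{(\alpha,\beta)}$, the variables $p_k-\E p_k$, $k\ge1$, converge to independent centered Gaussian variables with variances $k/(2\beta)$. The convergence holds for finite-dimensional distributions and for joint moments.
\end{theorem}

For partitions of a fixed size, the corresponding statement is due to Kerov \cite{Ker93,IO02} for $\beta=2$ and to M\'eliot \cite{Mel11} for $\beta=1$. Do{\l}\k{e}ga and F\'eray \cite{DF16} treated the Jack deformation of the Plancherel measure. These proofs use characters or Jack polynomials, and no such tool is known for the weight $d_\lambda^\beta$.

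\subsection{Fluctuations of lattice Coulomb gases}

Let $N$ be large. Consider $n=n(N)$ points $x_1<\dots<x_n$ in $\{\frac12,\frac32,\dots,N-\frac12\}$ with law
\begin{equation}\label{eq:model}
\PP(x)\ \propto\ \prod_{i<j}Q(x_j-x_i)\prod_i e^{-V_N(x_i)}.
\end{equation}
We fix $\beta>0$ and an interval $I=[e_-,e_+]\subset(0,1)$, called the band, which we parametrize by
\[
x(\vartheta)=\tfrac12(e_++e_-)+\tfrac12(e_+-e_-)\cos\vartheta,\qquad 0\le\vartheta\le\pi.
\]
The letters $c,C$ denote positive constants independent of $N$. We assume the following.
\begin{enumerate}
\item[(A1)] $Q$ is a fixed positive sequence, and the increments of $\log Q(r)-\beta\log r$ are $O(r^{-3})$.
\item[(A2)] $V_N(x)=NV(x/N)+v_N(x)$. Here $V\in C[0,1]\cap C^3(0,1)$ and $|V'(x)|\le C|\log (x(1-x))|$. Further, $|v_N|\le C\log N$ on $[\frac12,N-\frac12]$ and $|v_N''|\le CN^{-2}$ on $NI$.
\item[(A3)] There is a continuous $\rho:[0,1]\to[0,1]$ with $n=N\int\rho+O(1)$, such that $0<\rho<1$ exactly in the interior of $I$, and $\rho(x(\vartheta))$ is real analytic on $[0,\pi]$. For a suitable constant, the function
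\[
U(x)=V(x)-\beta\int\log|x-y|\,\rho(y)\,dy-\mathrm{const}
\]
vanishes on $I$ and satisfies $(1-2\rho(x))U(x)\ge c\dist(x,I)^C$ on $[0,1]\setminus I$.
\end{enumerate}
Condition (A3) describes the equilibrium measure of an analytic off-critical potential with one band. Each side of the band may be empty or saturated. No convexity is assumed of $V$ or of $-\log Q$.

\begin{theorem}\label{thm:clt}
Assume \textup{(A1)--(A3)}. Let $F\in C^3[0,1]$ and write $F(x(\vartheta))=\sum_{k\ge0}F_k\cos k\vartheta$. As $N\to\infty$,
\[
\sum_iF(x_i/N)-\E\sum_iF(x_i/N)\ \longrightarrow\ \mathcal N\Big(0,\ \frac1{2\beta}\sum_{k\ge1}kF_k^2\Big)
\]
in distribution and in all moments.
\end{theorem}

Joint convergence for several test functions follows by linearity.

\subsection{Crystallization}

Let $N\ge4$ be even. Choose $N/2$ of the $N$-th roots of unity, $z_1,\dots,z_{N/2}$, with probability proportional to $\prod_{i<j}|z_i-z_j|^\beta$. Put $s_k=1$ if $e^{2\pi ik/N}$ is chosen, and $s_k=-1$ otherwise.

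\begin{theorem}\label{thm:crystal}
There are absolute constants $\beta_0,c,C>0$ such that, for all $\beta\ge\beta_0$ and all $N$ and $k$,
\[
(-1)^k\,\E[s_0s_k]\ge 1-Ce^{-c\beta}\qquad\text{and}\qquad \Var\Big(\sum_j\operatorname{Re}z_j\Big)\le Ce^{-c\beta}.
\]
\end{theorem}

For the continuous gas on the circle, this variance tends to $1/\beta$ \cite{Joh88}. At $\beta=2$ the discrete gas converges locally to the discrete sine process, which has no long-range order. Hence the model has a phase transition, as predicted in the physics literature (see \cite{NS99}). For the discrete Gaussian chain with inverse square couplings, a related localization theorem is due to Fr\"ohlich and Zegarlinski \cite{FZ91}.

\subsection{An asymptotic symmetry}\label{sec:symmetry}

We now state the two propositions behind Theorem~\ref{thm:clt}. Throughout,
\[
L=\log N.
\]
Identify a configuration with the indicator function $\eta$ of the union of the occupied cells $[x_i-\frac12,x_i+\frac12]$. Fix a smooth function $\chi$ of integral one, supported in the interior of $I$. Define the \emph{background} on $[0,N]$ by $b_0(x)=\rho(x/N)+c_NN^{-1}\chi(x/N)$, where $c_N=O(1)$ makes $\int b_0=n$. For signed measures write
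\[
\cE(\mu,\mu')=-\beta\iint\log|x-y|\,d\mu(x)\,d\mu'(y),\qquad \cE(\mu)=\cE(\mu,\mu).
\]
For an absolutely continuous $f$ supported in $I$, let $\mu_f$ be the derivative of $f(\cdot/N)$, and put
\[
b_f=b_0+\mu_f,\qquad X(f)=\cE(\eta-b_0,\mu_f),\qquad
\|f\|^2=\cE(\mu_f)=\frac\beta2\iint\frac{(f(x)-f(y))^2}{(x-y)^2}\,dx\,dy.
\]
Spreading each charge over its cell and completing the square shows that $\PP\propto e^{-H_0}$, where
\begin{equation}\label{eq:H}
H_f(\eta)=\frac12\cE(\eta-b_f)+\sum_{i<j}w(x_j-x_i)+\int NU(x/N)\,\eta(x)\,dx+\sum_iR(x_i).
\end{equation}
Here $w$ is the difference between $-\log Q$ and the interaction of two cells, normalized to vanish at infinity. The function $R$ collects $v_N$, the error from averaging $NV(\cdot/N)$ over a cell, and the potential of the term $c_N\chi$. By (A1) and (A2),
\begin{equation}\label{eq:wR}
|w(r+1)-w(r)|\le \frac C{r^3},\qquad |R|\le CL,\qquad\text{and on $NI$:}\quad |R'|\le \frac{CL}N,\quad |R''|\le \frac C{N^2}.
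\end{equation}
Let $Z(f)=\sum_\eta e^{-H_f(\eta)}$ and $\PP_f=e^{-H_f}/Z(f)$. Since $H_f=H_0-X(f)+\frac12\|f\|^2$,
\begin{equation}\label{eq:phi}
\phi(f):=\log\frac{Z(f)}{Z(0)}=\log\E e^{X(f)}-\frac12\|f\|^2.
\end{equation}
So we have to show that $\phi$ is asymptotically linear.

For $A\ge1$ let $\Sigma_A=\{x:L^{-A}\le\rho(x)\le1-L^{-A}\}$. Let $\cF_A$ be the set of Lipschitz functions $f$ supported in $\Sigma_A$ with $\TV(f')\le L^A$, where $\TV$ denotes total variation. If $f\in\cF_A$ and $N$ is large, then $0\le b_f\le1$. From now on $N$ is large in terms of $A$, and constants may depend on $A$. Define the \emph{potential} and the \emph{height} by
\[
\Phi_f(z)=-\beta\int\log|z-y|\,(\eta-b_f)(y)\,dy,\qquad h_f(x)=\int_{-\infty}^x(\eta-b_f).
\]

\begin{proposition}\label{prop:rigid}
Let $f\in\cF_A$ and $s\in[0,N]$. There is a random variable $Y\ge0$ with $\PP_f(Y>y)\le Ce^{-y}$ such that the following hold.
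\begin{enumerate}
\item[(i)] $\sup|\Phi_f|\le C(Y+L)$ and $\sup|h_f|\le CL(Y+L)$.
\item[(ii)] If $Y\le L^2$, then $h_f(x)=0$ whenever $\dist(x,NI)\ge N^{1-c}$.
\item[(iii)] If $s/N\in\Sigma_A$, then $|h_f(x)-h_f(s)|\le C(Y+\log L)\log L$ for $|x-s|\le L^A$.
\end{enumerate}
\end{proposition}

\begin{definition}
A continuous function $g$ is \emph{admissible of level $A$} if $g=p-m\rho$, where $p$ and $m$ are integer-valued step functions that are supported in $\Sigma_A$, are bounded by $L^A$, and have at most $A$ jumps.
\end{definition}

By (A3), $|\rho'|$ and $|\rho''|$ are at most $L^{O(1)}$ on $\Sigma_A$. Hence such a $g$ lies in $\cF_{A'}$ for some $A'$ depending on $A$.

\begin{proposition}\label{prop:period}
For every $A$, uniformly over $f\in\cF_A$ and admissible $g$ of level $A$,
\[
\phi(f+g)=\phi(f)+\phi(g)+O(L^{-A}).
\]
\end{proposition}

The reason is as follows. Translating a stretch of particles by $m$ sites, and raising their labels by $p$, changes the height there by about $p-m\rho$. Where $(p,m)$ jumps, one has to insert or delete $|\Delta m|$ sites carrying $|\Delta p|$ particles. Continuity of $g$ says that $\rho=\Delta p/\Delta m$ at such a point. The inserted block is then electrically neutral, and its cost is local. We show that the averaged local cost does not depend on $f$, without identifying it. Theorem~\ref{thm:clt} follows because admissible functions, built from Farey fractions, form a very fine lattice when $\rho$ is not constant.

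Several ingredients have precedents. Comparing partition functions by insertion goes back to Widom \cite{Wid63}. Controlling a small deformation by a large one through convexity is an idea used by Lebl\'e and Serfaty \cite{LS18} for the planar Coulomb gas. Thoma \cite{Tho25} applied a maximum principle to the random potential of continuous Coulomb gases. The piecewise linear functions attached to Farey fractions are the Schauder hats of Mundici \cite{Mun94}.

\section{Proofs of Theorem \ref{thm:kerov} and Theorem \ref{thm:clt}}

We use the following estimate. If $g$ is supported in $I$, $|g|\le S$ and $|g(x)-g(y)|\le\Lambda|x-y|^{1/2}$, then
\begin{equation}\label{eq:norm}
\|g\|^2\le C\,S\,\TV(g)\log(2+\Lambda/S).
\end{equation}
Indeed, $\int(g(x+t)-g(x))^2dx\le\min(2S,\Lambda\sqrt t)\min(t,2)\TV(g)$ for $t>0$, and we integrate this against $t^{-2}dt$. Functions on $I$ will also be regarded as functions of $\vartheta$. A Lipschitz function of $\vartheta$ is H\"older continuous of order $\frac12$ in $x$.

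\begin{proof}[Proof of Theorem \ref{thm:clt}]
\textbf{Step 1: Reduction to $X(f)$.} Let $f=-\frac1{\pi\beta}\sum_{k\ge1}F_k\sin k\vartheta$ on $I$, and $f=0$ elsewhere. This is a $C^2$ function of $\vartheta\in[0,\pi]$. The expansion
\[
\log|\cos\vartheta-\cos\vartheta'|=-\log2-2\sum_{k\ge1}\frac{\cos k\vartheta\cos k\vartheta'}k
\]
shows that $G(x)=F(x)-F_0+\beta\int\log|x-y|\,df(y)$ vanishes on $I$, and that $\|f\|^2=\frac1{2\beta}\sum kF_k^2$. Outside $I$ we have $|G'(x)|\le C\dist(x,I)^{-1/2}$. The midpoint rule and an integration by parts give
\[
\sum_iF(x_i/N)=\int F(x/N)b_0(x)\,dx+X(f)-\int h_0(Nx)\,dG(x)+O(1/N).
\]
By Proposition~\ref{prop:rigid}(i) and (ii), all absolute moments of the last integral tend to zero. It is therefore enough to find numbers $a_N$ such that $X(f)-a_N\to\mathcal N(0,\|f\|^2)$ in all moments.

\smallskip
\textbf{Step 2: Approximation by Farey fractions.} Let $\varrho(\vartheta)=\rho(x(\vartheta))$. Let $0=\vartheta_0<\dots<\vartheta_d=\pi$ consist of the endpoints and the zeros of $\varrho'$. Put $\delta=L^{-3}$. Cut off $df/d\vartheta$ smoothly at distance $\delta$ from each $\vartheta_i$, and restore the zero integral by adding $O(\delta)$ times a fixed bump function. This gives a function $\tilde f$ with $\TV(f-\tilde f)\le C\delta$ and $|\tilde f''|\le C/\delta$. It is constant within distance $\delta$ of each $\vartheta_i$, and zero near $0$ and $\pi$.

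The zeros of $\varrho'$ have finite order. Hence, for some $C_1$, we can write $\tilde f=\zeta_i\circ\varrho$ on $[\vartheta_i,\vartheta_{i+1}]$, where $\zeta_i\in C^2[0,1]$ and $|\zeta_i''|\le L^{C_1}$. We can take $\zeta_i$ bounded, constant within $L^{-C_1}$ of each of $\varrho(\vartheta_i)$ and $\varrho(\vartheta_{i+1})$, and zero within $L^{-C_1}$ of $0$ and $1$. With $\zeta_{-1}=0$,
\[
\tilde f=\sum_{i=0}^{d-1}(\zeta_i-\zeta_{i-1})(\varrho)\,\ind_{[\vartheta_i,\pi]},
\]
and $\zeta_i-\zeta_{i-1}$ vanishes within $L^{-C_1}$ of the set $O_i=\{0,1,\varrho(\vartheta_i)\}$.

Let $K=\lceil L^{C_2}\rceil$, where $C_2$ is large in terms of $C_1$ and $\varrho$. Consider the fractions $r\in[0,1]$ with denominator $q(r)\le K$. Two consecutive ones $a/q<a'/q'$ satisfy $a'q-aq'=1$ and differ by at most $1/K$. Let $s_r$ be the piecewise linear function that equals $1/q(r)$ at $r$ and zero at the other fractions. If the neighbours of $r$ are $a_\pm/q_\pm$, the two nonzero pieces of $s_r$ are $q_-y-a_-$ and $a_+-q_+y$. They have integer coefficients. Therefore the functions
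\[
g_\iota=s_r(\varrho)\,\ind_{[\vartheta_i,\pi]},\qquad \iota\in\cI:=\{(i,r):0\le i<d,\ \dist(r,O_i)\ge2/K\},
\]
are admissible of a fixed level. We write $q(\iota)=q(r)$. At most $dq$ indices have $q(\iota)=q$.

For $v\in\R^{\cI}$ put $g_v=\sum v_\iota g_\iota$. The vector $v^*_{i,r}=q(r)(\zeta_i-\zeta_{i-1})(r)$ corresponds to linear interpolation at the fractions. Thus $|v^*|_\infty\le CK$ and
\begin{equation}\label{eq:approx}
\TV(f-g_{v^*})\le C\delta+CL^{C_1}/K\le CL^{-3}.
\end{equation}
Define $\psi(v)=\phi(g_v)-\sum v_\iota\phi(g_\iota)$. All vectors below have entries of size $O(K)$. Applying Proposition~\ref{prop:period} at most $CK^3$ times, with $A$ large, gives
\begin{equation}\label{eq:per}
\psi(v+z)=\psi(v)+O(K^{-10})\qquad\text{for } z\in\Z^{\cI}.
\end{equation}
We claim that
\begin{equation}\label{eq:claim}
\psi(tv^*)\to0\qquad\text{for each fixed } t\in\R.
\end{equation}
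This suffices. By \eqref{eq:norm} and \eqref{eq:approx}, $\|g_{v^*}\|\to\|f\|$. So \eqref{eq:phi} and \eqref{eq:claim} say that $\E e^{t(X(g_{v^*})-a_N)}\to e^{t^2\|f\|^2/2}$, where $a_N=\sum v^*_\iota\phi(g_\iota)$. Moreover $|X(f)-X(g_{v^*})|\le CL^{-3}\sup|\Phi_0|$, and all moments of this tend to zero by Proposition~\ref{prop:rigid}(i).

\smallskip
\textbf{Step 3: Large denominators.} Call $\iota$ \emph{fine} if $q(\iota)>\log K$, and \emph{coarse} otherwise. Let $\iota$ be fine and $q=q(\iota)$. By \eqref{eq:norm}, $\|g_\iota\|^2\le Cq^{-2}\log K\le C/q$. Fix $v$, let $\mathbf e_\iota$ be the coordinate vector, and set
\[
S(s)=\exp\{\psi(v+s\mathbf e_\iota)-\psi(v)\}.
\]
By \eqref{eq:phi}, $S(s)e^{s^2\|g_\iota\|^2/2}$ is the moment generating function of a bounded real random variable. By \eqref{eq:per}, $S(s)=1+O(K^{-10})$ at the integers $|s|\le K$.

Use this first at $s=\pm\lceil\sqrt q\,\rceil$. It shows that the entire function $S$ is bounded by $C$ in the disc $|s|\le\sqrt q$. Cauchy's estimate gives $|S^{(6)}|\le Cq^{-3}$ on $[0,5]$. Interpolating at $0,1,\dots,5$, we get $S=1+O(q^{-3})$ on $[0,1]$. The sum of $q(\iota)^{-3}$ over fine indices is $O(1/\log K)$. Changing one coordinate at a time and using \eqref{eq:per}, we obtain
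\begin{equation}\label{eq:coarse}
\psi(v)-\psi(v')=O(1/\log K)\quad\text{if all coarse coordinates of $v-v'$ are integers.}
\end{equation}

\smallskip
\textbf{Step 4: Small denominators.} Let $\cI_0$ be the set of coarse indices with $v^*_\iota\ne0$, and let $\iota=(i,r)\in\cI_0$. Then $\dist(r,O_i)\ge L^{-C_1}$. Define $\chi_r$ on $\mathbb C$ to be $1$ for $|y-r|\le K^{-1/2}$, to be $0$ for $|y-r|\ge K^{-1/4}$, and to be linear in $\log|y-r|$ in between. Its Dirichlet integral is $O(1/\log K)$. We first check that
\begin{equation}\label{eq:cap}
\|\chi_r(\varrho)\ind_{[\vartheta_i,\pi]}\|^2\le C/\log K.
\end{equation}
In a fixed complex neighbourhood of $[0,\pi]$, the function $\varrho$ is holomorphic and at most $C$-to-one. The components of $\{|\varrho-r|\le K^{-1/4}\}$ that meet $[\vartheta_i,\pi]$ have diameter at most $CK^{-c}$. They are at distance at least $cL^{-C_1}$ from $\vartheta_i$ and from $\pi$. For large $C_2$ they therefore lie in the strip $\vartheta_i<\operatorname{Re}\vartheta<\pi$, on which $x(\vartheta)$ is conformal. Take $\chi_r\circ\varrho$ on these components and zero elsewhere. In the $x$-plane, this is an extension of the function in \eqref{eq:cap} with Dirichlet integral $O(1/\log K)$. Dirichlet's principle gives \eqref{eq:cap}.

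Define $u^\iota\in\R^\cI$ by $u^\iota_{i,r'}=q(r')\chi_r(r')/q(r)$, with the other coordinates zero. Distinct coarse fractions differ by at least $(\log K)^{-2}$. Hence the only nonzero coarse coordinate of $u^\iota$ is $u^\iota_\iota=1$. The difference between $q(r)g_{u^\iota}$ and the function in \eqref{eq:cap} has supremum $O(K^{-1/2})$, bounded variation and H\"older constant $O(K)$. By \eqref{eq:norm} and \eqref{eq:cap},
\[
\sum_{\iota\in\cI_0}\|g_{u^\iota}\|^2\le\sum_{\iota\in\cI_0}\frac C{q(\iota)^2\log K}\le\frac{C\log\log K}{\log K}\to0.
\]
By \eqref{eq:phi}, $\psi(v)+\frac12\|g_v\|^2$ is convex. So for independent centered variables $\xi_\iota\in[-1,1]$, Jensen's inequality gives
\[
\psi(v)\le\E\,\psi\Big(v+\sum_{\iota\in\cI_0}\xi_\iota u^\iota\Big)+o(1).
\]
Take $v=tv^*$ and $\xi_\iota\in\Z-tv^*_\iota$. By \eqref{eq:coarse}, $\psi(tv^*)\le\psi(0)+o(1)$. Next take $v=0$ and $\xi_\iota\in\Z+tv^*_\iota$. This gives $\psi(0)\le\psi(tv^*)+o(1)$. Since $\psi(0)=0$, we have proved \eqref{eq:claim}.
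\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kerov}]
By the hook length formula, deleting a first row of length $j$ multiplies the weight of $\lambda$ by at least $(j!/\tau^j)^\beta$. Hence $M^{(\alpha,\beta)}(\lambda_1=j)\le(e/3)^{\beta j}$ for $j\ge3\tau$, and the same holds for the first column. Put $n=\lceil3\tau\rceil$ and $N=2n$. Since $p_k$ is polynomially bounded in the lengths of the first row and column, we may condition on $\lambda$ fitting in an $n\times n$ square.

By the Frobenius formula for $d_\lambda$, the points $\lambda_i-i+n+\frac12$, $1\le i\le n$, then have the law \eqref{eq:model} with $Q(r)=r^\beta$ and $V_N(x)=\beta\log\Gamma(x+\frac12)-\beta x\log\tau$. Stirling's formula gives (A2) with $V(x)=\beta(x\log6x-x)$.

Put $u=6x-3$. Let $\rho=\frac1\pi\arccos\frac u2$ for $|u|\le2$, with $\rho=1$ to the left and $\rho=0$ to the right. This is the density of the limit shape of \cite{LS77,VK77}, and $\rho(x(\vartheta))=\vartheta/\pi$. An integration by parts gives
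\[
U'(x)=\frac\beta\pi\int_{-2}^2\frac{\log|u-y|}{\sqrt{4-y^2}}\,dy=\beta\operatorname{arccosh}\max(1,|u|/2),
\]
so (A3) holds. Up to a constant, $p_k$ is the linear statistic of a polynomial of degree $k$ whose coefficients tend to those of $T_k(u/2)$. The result follows from Theorem~\ref{thm:clt}.
\end{proof}

\section{Proof of Proposition \ref{prop:rigid}}

Write $\Phi=\Phi_f$ and $h=h_f$. The function $\Phi$ is continuous on the Riemann sphere and vanishes at infinity. Its Laplacian is the measure $-2\pi\beta(\eta-b_f)$ on the real line. Since $|\eta-b_f|\le1$, for each real $a$ there is a number $D_a=O(L)$ such that
\begin{equation}\label{eq:unit}
\Phi(y)=\Phi(a)+D_a(y-a)+O(1)\qquad\text{for real $y$ with } |y-a|\le1.
\end{equation}
We also have, for $t\ge2$,
\begin{equation}\label{eq:test}
|h(a\pm t)-h(a)|\le C+C\log t\sup_{|z-a|\le3t}|\Phi(z)-\Phi(a)|.
\end{equation}
To see this for $a+t$, integrate $\Delta(\Phi-\Phi(a))$ against
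\[
\omega(x+iy)=\omega_1\Big(\frac{x-a}{\sqrt{1+y^2}}\Big)\,\omega_1\Big(\frac{a+t-x}{\sqrt{1+y^2}}\Big)\,\omega_2(y/t).
\]
Here $\omega_1$ is smooth, zero on $(-\infty,-1]$ and one on $[0,\infty)$, and $\omega_2$ is smooth and supported in $[-1,1]$ with $\omega_2(0)=1$. One has $\int|\Delta\omega|\le C\log t$, which gives \eqref{eq:test}.

Let $\Delta_{ij}$ be the change in $H_f$ when the contents of the sites $i$ and $j$ are exchanged. The exchange is a bijection, so $\PP_f(\Delta_{ij}<-y)\le e^{-y}$. Let $Y$ be the least non-negative number with $\Delta_{ij}\ge-Y-3\log(2+|i-s|+|j-s|)$ for all $i,j$. A union bound gives $\PP_f(Y>y)\le Ce^{-y}$.

Let $\Psi(i)$ be $R(i)$ plus the average of $\Phi+NU(\cdot/N)$ over the cell of $i$. If $i$ is occupied and $j$ is empty, \eqref{eq:H} gives $\Delta_{ij}=\Psi(j)-\Psi(i)+\beta\log|i-j|+O(1)$. Hence, for all such pairs,
\begin{equation}\label{eq:exchange}
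\Psi(i)-\Psi(j)\le Y+C\log(2+|i-s|+|j-s|).
\end{equation}

\smallskip
\textbf{Parts (i) and (ii).} The function $\Phi$ is subharmonic off the support of $(\eta-b_f)_+$. So it attains its maximum in an occupied cell $i$ on which $b_f$ is not identically $1$. This cell is not contained in a saturated region, and hence $NU(\cdot/N)\ge-CL$ on it. Similarly, $\Phi$ attains its minimum in an empty cell $j$ on which $NU(\cdot/N)\le CL$. By \eqref{eq:wR}, \eqref{eq:unit} and \eqref{eq:exchange}, $\max\Phi-\min\Phi\le Y+CL$. Together with $\Phi(\infty)=0$ and \eqref{eq:test}, this proves (i).

Now compare an arbitrary occupied cell with $j$, and an arbitrary empty cell with $i$. We get $NU(\cdot/N)\le C(Y+L)$ on the first and $NU(\cdot/N)\ge-C(Y+L)$ on the second. By (A3), if $Y\le L^2$ then $\eta=b_f$ at distance $N^{1-c}$ or more from $NI$. This proves (ii).

\smallskip
\textbf{Part (iii).} We work in the disc $|z-s|\le\sqrt N$. On its real diameter, $U(\cdot/N)=0$, the function $R$ varies by $O(1)$, and $\frac12L^{-A}\le b_f\le1-\frac12L^{-A}$. For a large constant $C_*$ put
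\[
\gamma(x+iy)=C_*\log\big|x-s+i(|y|+L^{A+1})\big|.
\]
The Laplacian of $\gamma$ is a measure on the real line with density between $0$ and $2C_*L^{-A-1}$. So $\Phi-\gamma$ is subharmonic off the occupied cells, and $\Phi+\gamma$ is superharmonic off the empty cells. Thus $\Phi-\gamma$ has a maximum point $z_+$ on the boundary circle or in an occupied cell. Likewise $\Phi+\gamma$ has a minimum point $z_-$ on the circle or in an empty cell. We claim that
\begin{equation}\label{eq:barrier}
\Phi(z_+)-\Phi(z_-)\le\gamma(z_+)+\gamma(z_-)+Y+C.
\end{equation}
If one of the two points is at distance at least $\frac12\sqrt N$ from $s$, then $\gamma\ge C_*L/3$ there, and \eqref{eq:barrier} follows from $\max\Phi-\min\Phi\le Y+CL$. Otherwise both points are real and interior. Since $|\gamma'|\le1$ on $\R$, extremality and \eqref{eq:unit} force $D_{z_\pm}=O(1)$. So $\Phi$ varies by $O(1)$ on each of the two cells, and \eqref{eq:barrier} follows from \eqref{eq:exchange}.

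By the choice of $z_\pm$, \eqref{eq:barrier} implies $|\Phi(z)-\Phi(s)|\le\gamma(z)+\gamma(s)+Y+C$ throughout the disc. For $|z-s|\le3L^A$ this is at most $Y+C\log L$. Now \eqref{eq:test} gives (iii). \qed

\section{Proof of Proposition \ref{prop:period}}

Let $f\in\cF_A$, and let $g=p-m\rho$ be admissible of level $A$. Enlarging $A$, we may assume that $f\pm g\in\cF_A$. Let $y_1<\dots<y_k$ be the points where $(p,m)$ jumps, and let $(\Delta p_j,\Delta m_j)$ be the jumps. Put
\[
r_j=\rho(y_j),\qquad q_j=|\Delta m_j|,\qquad \sigma_j=\operatorname{sign}\Delta m_j.
\]
Continuity of $g$ gives $\Delta p_j=r_j\Delta m_j$. Hence $1\le q_j\le2L^A$ and $r_jq_j$ is an integer. We use two further lengths,
\[
\ell=\lceil L^{2A+7}\rceil,\qquad M=\lfloor N^{1/10}\rfloor.
\]
Fix windows $W_1<\dots<W_k$, each made of $M$ consecutive integers, at mutual distances at least $10M$, with $W_j$ within $CM$ of $Ny_j$. They do not depend on $f$, and we use the same windows for $-g$.

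View a configuration as a word in the letters $0$ and $1$, and integers as \emph{cuts} between letters. A \emph{$j$-block} is a word of length $q_j$ with $r_jq_j$ ones. The \emph{$j$-height} of a word is a primitive of the function that equals $(\text{letter})-r_j$ on each cell. It takes equal values at the two ends of a $j$-block. A block is \emph{$D$-regular} if its $j$-height stays within $D$ of this value. A cut $t$ is $D$-regular if the $j$-height on $[t-\ell,t+\ell]$ stays within $D$ of its value at $t$. In the $M$-neighbourhood of $W_j$, the $j$-height of a configuration differs from $h_f$ by a constant plus $o(1)$. Call $\eta$ \emph{rigid} if $\sup|h_f|\le L^3$.

An \emph{operation} on $\eta$ consists of a cut $t_j\in W_j$ and a $j$-block $B_j$ for each $j$. If $\sigma_j=1$, we insert $B_j$ at $t_j$. If $\sigma_j=-1$, we require $B_j$ to be the subword of $\eta$ starting at $t_j$, and we delete it. Since $\sum\Delta m_j=\sum\Delta p_j=0$, the resulting word $\eta'$ is again a configuration. Let $u_j$ consist of the $\ell$ letters on each side of $B_j$. We regard it as the neighbourhood of a cut in the word without $B_j$.

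\begin{lemma}\label{lem:energy}
There are functions $E_j(u,B)$ and $E_j(B)$, independent of $f$ and of the signs $\sigma_j$, with the following properties.
\begin{enumerate}
\item[(a)] If $\eta$ is rigid and the blocks are $3L^3$-regular, then, with $\kappa(g)=\int R\,d\mu_g$,
\[
H_{f+g}(\eta')-H_f(\eta)=\kappa(g)+\sum_j\sigma_jE_j(u_j,B_j)+O(L^{-A-1}).
\]
\item[(b)] If $u$ and $B$ are $D$-regular and $D\ge1$, then $E_j(u,B)=E_j(B)+O(D^2\log\ell)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Change $b_f$ to the constant $r_j$ on the $M$-neighbourhood of each $W_j$, and spread the difference of mass over an adjacent interval of length $M$. Call the new background $b$. Apply the operation to $b$ as well, with density $r_j$ on inserted intervals, and call the result $b'$. We claim that
\begin{equation}\label{eq:background}
\|b-b_f\|_1+\|b'-b_{f+g}\|_1\le L^{O(1)}M^2/N.
\end{equation}
Within $CM$ of $Ny_j$, all four backgrounds equal $r_j+O(L^{O(1)}M/N)$. Elsewhere $b=b_f$ and $b'(x)=b_f(x-m)$, where $m=m(x/N)$. Since $g'=-m\rho'$, the terms of order $1/N$ in $\rho((x-m)/N)-\rho(x/N)-g'(x/N)/N$ cancel. The remaining terms have integral $L^{O(1)}/N$, by the bounds on $\rho''$ and $\TV(f')$. This proves \eqref{eq:background}.

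The signed densities $\nu=\eta-b$ and $\nu'=\eta'-b'$ have total mass zero. Their primitives $h$ and $h'$ are $O(L^3)$, so their potentials are $O(L^4)$. By \eqref{eq:background}, replacing $\eta-b_f$ and $\eta'-b_{f+g}$ by $\nu$ and $\nu'$ in \eqref{eq:H} costs $O(N^{-1/2})$. The term containing $U$ does not change, because the operation takes place inside the band. The term containing $R$ changes by
\[
\kappa(g)-\int R'(x)\,(h'(x)-h(x))\,dx+O(N^{-1/2}).
\]
Away from the blocks, $h'$ is a translate of $h$ by at most $L^A$ on each of boundedly many intervals. Moving the translations onto $R'$ and using \eqref{eq:wR}, we see that the integral is $L^{O(1)}/N$.

It remains to treat the first two terms of \eqref{eq:H}. We pass from $\nu$ to $\nu'$ one block at a time, so it is enough to consider the insertion of one block of length $q$ at a cut $t$. Write $-\beta\log|x|=G_0+G_1$. Here $G_1$ is smooth and even, equals $-\beta\log|x|$ for $|x|\ge\ell$, and satisfies $|G_1^{(a)}(x)|\le C(\ell+|x|)^{-a}$ for $a=2,3$. Thus $G_0$ is supported in $[-\ell,\ell]$, and $|G_0''(x)|\le C/x^2$ for $x\neq0$. Split $w$ into its parts of range at most $\ell$ and more than $\ell$.

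The energy with kernel $G_1$ is $-\frac12\iint G_1''(x-y)h(x)h(y)\,dx\,dy$. Under the insertion, pairs with a point in the block contribute $O(qL^6/\ell)$. Pairs on opposite sides of the block move apart by $q$, and contribute at most
\[
CqL^6\iint_{x<t<y}(\ell+y-x)^{-3}\,dx\,dy\le CqL^6/\ell.
\]
By \eqref{eq:wR}, the long-range part of $w$ contributes $O(q/\ell)$. These errors are $O(L^{-A-1})$. Define $E_j(u,B)$ as the change in the two short-range parts. It depends only on $u$ and $B$, because the background near the cut is the constant $r_j$. This proves (a).

Let $E_j(B)$ be the short-range energy of the block alone. Then $E_j(u,B)-E_j(B)$ is a signed sum of three interactions, each between the charges on the two sides of a cut. Integrate by parts on both sides, using the primitives that vanish at the cut. Each interaction through $G_0$ is then at most
\[
C\int_0^\ell\!\!\int_0^\ell\frac{\min(x,D)\min(y,D)}{(x+y)^2}\,dx\,dy\le CD^2\log\ell.
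\]
Each interaction through $w$ is at most $\sum_{r\le\ell}r|w(r)|\le C\log\ell$. This proves (b).
\end{proof}

Deletions are always possible in a rigid configuration. Indeed, the increment of the $j$-height over $[t,t+q_j]$ is an integer, and it changes by at most one when $t$ increases by one. As long as it does not vanish it keeps its sign, and the height drifts by at least one every $q_j$ steps. Therefore
\begin{equation}\label{eq:blocks}
\text{in a rigid configuration, $j$-blocks start at $M/L^{A+4}$ or more cuts of $W_j$.}
\end{equation}
Let $Z_j(D)$ be the sum of $e^{-E_j(B)}$ over $D$-regular $j$-blocks. It is positive for $D\ge1$, since the ones in a block can be spaced evenly. Put
\[
c_D(g)=-\kappa(g)+\sum_j\sigma_j\log Z_j(D).
\]
This does not depend on $f$, and $c_D(-g)=-c_D(g)$.

\begin{lemma}\label{lem:rough}
With $D=3L^3$, we have $\phi(f+g)-\phi(f)=c_D(g)+O(L^7)$.
\end{lemma}

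The point of this lemma is that the exponent $7$ does not depend on $A$.

\begin{proof}
For each rigid $\eta$, choose cuts $t_j\in W_j$ at which $j$-blocks start. These cuts and blocks, and the corresponding $u_j$, are $D$-regular. Perform the operation with every choice of $D$-regular inserted blocks. By Lemma~\ref{lem:energy},
\[
e^{-H_f(\eta)}\prod_{\sigma_j=1}e^{-E_j(B_j)}\le e^{\kappa(g)+CL^7}\,e^{-H_{f+g}(\eta')}\prod_{\sigma_j=-1}e^{-E_j(B_j)}.
\]
Sum over $\eta$ and the inserted blocks. They are determined by $\eta'$, the cuts and the deleted blocks, and there are $M^k$ choices of cuts. Also $\PP_f(\text{rigid})\ge\frac12$ by Proposition~\ref{prop:rigid}. Hence $\phi(f+g)-\phi(f)\ge c_D(g)-CL^7$. The same inequality for the pair $(f+g,-g)$ gives the upper bound.
\end{proof}

\begin{lemma}\label{lem:convex}
$\phi(f+g)+\phi(f-g)-2\phi(f)\ge-CL^{-A-1}$.
\end{lemma}

\begin{proof}
Now take $D=L^{1/5}$. Call an operation \emph{regular} if all $u_j$ and $B_j$ are $D$-regular, and put $\pi_j(u,B)=e^{-E_j(u,B)}/Z_j(D)$. For a cut $t$ of $\eta$ with neighbourhood $u$, define two local quantities.
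\begin{itemize}
\item $i_j(\eta,t)$ is the sum of $\pi_j(u,B)$ over $D$-regular $j$-blocks $B$ if $u$ is $D$-regular, and is zero otherwise.
\item $d_j(\eta,t)$ is one if a $D$-regular $j$-block starts at $t$ and its deletion leaves a $D$-regular cut, and is zero otherwise.
\end{itemize}
By Lemma~\ref{lem:energy}(b), a nonzero $i_j$ lies between $e^{-\sqrt L}$ and $e^{\sqrt L}$. Let $\mathsf I_j(\eta)$ and $\mathsf D_j(\eta)$ be the sums of $i_j$ and $d_j$ over $t\in W_j$, and set
\[
P_+=\prod_{\sigma_j=1}\mathsf I_j\prod_{\sigma_j=-1}\mathsf D_j,\qquad
P_-=\prod_{\sigma_j=1}\mathsf D_j\prod_{\sigma_j=-1}\mathsf I_j.
\]

Call $\eta$ \emph{good} if it is rigid and, in each window, at most $Me^{-L^{1/7}}$ cuts $t$ have $|h_f(x)-h_f(t)|>D/2$ for some $|x-t|\le2\ell$. By Proposition~\ref{prop:rigid}(iii), with a larger $A$, a given cut has this property with probability at most $Ce^{-L^{1/6}}$. By Markov's inequality, $\PP_f(\text{good})\ge1-Ce^{-L^{1/7}}$. For good $\eta$, \eqref{eq:blocks} shows that
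\begin{equation}\label{eq:degrees}
\mathsf I_j(\eta)\ge MN^{-o(1)},\qquad \mathsf D_j(\eta)\ge MN^{-o(1)}.
\end{equation}

Define $\tilde P_-$ in the same way as $P_-$, with each window $W_j$ translated by $m(y_j-)$. Suppose that $\eta'$ results from a good $\eta$ by an operation. The terms in the sums defining $\tilde P_-(\eta')$ are those defining $P_-(\eta)$, except for $O(\ell)$ terms near the blocks and near the ends of the windows. Each term is at most $N^{o(1)}$. So \eqref{eq:degrees} gives
\begin{equation}\label{eq:stable}
\tilde P_-(\eta')=(1+O(N^{-1/20}))\,P_-(\eta).
\end{equation}
By Lemma~\ref{lem:energy}(a) and \eqref{eq:stable}, every regular operation on a good $\eta$ satisfies
\[
\frac{e^{-H_f(\eta)}}{P_-(\eta)}\prod_{\sigma_j=1}\pi_j(u_j,B_j)\le e^{-c_D(g)+CL^{-A-1}}\,\frac{e^{-H_{f+g}(\eta')}}{\tilde P_-(\eta')}\prod_{\sigma_j=-1}\pi_j(u_j,B_j).
\]
Sum over good $\eta$ and regular operations. For fixed $\eta$, the products on the left add up to $P_+(\eta)$. For fixed $\eta'$, the pair consisting of $\eta$ and the operation is determined by the deleted blocks and by the positions of the cuts in $\eta'$. These positions lie in the translated windows. Hence the products on the right add up to at most $\tilde P_-(\eta')$. Writing $\E_f$ for expectation under $\PP_f$, we obtain
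\[
\frac{Z(f+g)}{Z(f)}\ge e^{c_D(g)-CL^{-A-1}}\,\E_f\Big[\ind_{\rm good}\frac{P_+}{P_-}\Big].
\]
Replacing $g$ by $-g$ changes the sign of $c_D(g)$ and exchanges $P_+$ with $P_-$. Multiply the two inequalities and apply the Cauchy--Schwarz inequality:
\[
\frac{Z(f+g)Z(f-g)}{Z(f)^2}\ge e^{-CL^{-A-1}}\,\PP_f(\text{good})^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:period}]
Let $T=\lceil L^{A+7}\rceil$ and $\delta_t=\phi(f+(t+1)g)-\phi(f+tg)$. Choose $A'\ge2A+7$ so large that $Tg$ is admissible of level $A'$ and $f+tg\in\cF_{A'}$ for $|t|\le2T$. We apply the last two lemmas at level $A'$.

Lemma~\ref{lem:convex} gives $\delta_t\ge\delta_{t-1}-CL^{-A'}$ for integers $|t|\le T$. Therefore
\[
\frac{\phi(f)-\phi(f-Tg)}T-CL^{-A}\le\delta_0\le\frac{\phi(f+Tg)-\phi(f)}T+CL^{-A}.
\]
By Lemma~\ref{lem:rough}, both fractions equal $c_{3L^3}(Tg)/T+O(L^{-A})$. So, up to $O(L^{-A})$, the difference $\phi(f+g)-\phi(f)$ does not depend on $f$. Comparing with $f=0$ finishes the proof.
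\end{proof}

\section{Proof of Theorem \ref{thm:crystal}}

We need a finite-volume form of the theorem of Newman and Schulman \cite{NS86} on long-range percolation. The proof below is the renormalization argument of Duminil-Copin, Garban and Tassion \cite{DGT24}.

\begin{lemma}\label{lem:perc}
Join each pair of vertices of a cycle independently, with probability $1-e^{-b/r^2}$ for a pair at distance $r$. If $b$ exceeds an absolute constant, then any two given vertices are connected with probability at least $1-Ce^{-b}$.
\end{lemma}

\begin{proof}
Let $m_k=20(k+1)^2$, $\ell_0=\theta_0=1$, $\ell_{k+1}=m_k\ell_k$ and $\theta_{k+1}=\theta_k(1-2/m_k)$. Then $\theta_k>3/4$. A $k$-arc is an arc of $2\ell_k$ vertices. It is good if the edges inside it form a cluster with at least $2\theta_k\ell_k$ vertices. The large clusters of two good $k$-arcs that share $\ell_k$ vertices must meet. Let $\epsilon_k$ be the probability that a $k$-arc is bad, so that $\epsilon_0=e^{-b}$.

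Cover a $(k+1)$-arc by $2m_k-1$ successive $k$-arcs with overlaps $\ell_k$. If they are all good, so is the large arc. Suppose that only the $i$-th is bad, and put $d=\min(i,2m_k-i)$. The $k$-arcs disjoint from it produce one cluster on its left and one on its right. If $d\le2$, one of these already makes the large arc good. If $d\ge3$, it is good as soon as an edge joins the two clusters.

In the latter case, each cluster fills at least half of each of $d-1$ successive segments of length $\ell_k$. The edges between the clusters lie in none of the covering $k$-arcs. Given the edges inside these arcs, the probability that there is no joining edge is at most
\[
\exp\Big(-\frac b4\sum_{s,t=1}^{d-1}(s+t+2)^{-2}\Big)\le d^{-cb}.
\]
For large $b$ this gives $\epsilon_{k+1}\le\epsilon_k/8+2m_k^2\epsilon_k^2$, and by induction $\epsilon_k\le4^{-k}e^{-b}$.

Take the largest $k$ for which $k$-arcs exist, and cover the cycle by at most $3m_k$ successive overlapping $k$-arcs. For each of the two given vertices, choose a nested sequence of covering arcs that contain it, one at each scale. The vertices are connected if all arcs of the top cover, and all arcs covering the chosen ones, are good. This fails with probability at most $C\sum_km_k\epsilon_k\le Ce^{-b}$.
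\end{proof}

We also use the following log-concavity theorem.

\begin{result}[Theorem 4 of \cite{BKM}]\label{res:BKM}
Let $Q_{i,j}$ and $w_i$ be log-concave sequences on $\Z$ without internal zeros. Under the probability measure on integers $h_1<\dots<h_n$ proportional to $\prod_{i<j}Q_{i,j}(h_j-h_i)\prod_iw_i(h_i)$, each $h_i$ has a log-concave distribution.
\end{result}

\begin{proof}[Proof of Theorem \ref{thm:crystal}]
Define heights on $\Z/N\Z$ by $S_k-S_{k-1}=s_k$. This is consistent because $\sum s_k=0$. Let $G(r)=-\log|2\sin(\pi r/N)|$ for $r\ne0$ and $G(0)=0$. Put $J(r)=G(r+1)+G(r-1)-2G(r)$. Up to a constant, the energy of the gas is
\[
\frac\beta8\sum_{j,k}s_js_kG(j-k)=\frac\beta8\sum_{j<k}J(k-j)(S_k-S_j)^2,
\]
by summation by parts. The nearest-neighbour terms are constant. For $2\le r\le N/2$,
\begin{equation}\label{eq:J}
J(r)=-\log\Big(1-\frac{\sin^2(\pi/N)}{\sin^2(\pi r/N)}\Big)\ge\frac4{\pi^2r^2}.
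\end{equation}

We now use the standard Ising representation of the signs of a height function (see \cite{She05}). Normalize $S$ by taking $S_0=\pm1$ with an independent fair sign, and condition on $|S|$. The signs of the nonzero heights then form a ferromagnetic Ising model without external field. The couplings are $\frac\beta4J(k-j)|S_j||S_k|$, except that neighbouring nonzero heights are forced to have the same sign.

At even sites $S$ is odd, so $|S|\ge1$. By \eqref{eq:J} and Griffiths' inequality, the correlations between even sites dominate those of the Ising model on a cycle of length $N/2$ with couplings $b/r^2$, where $b=\beta/(4\pi^2)$. The random-cluster representation of that model dominates independent percolation with edge probabilities $\tanh(b/r^2)\ge1-e^{-b/r^2}$ (see \cite{ACCN88}). For even $k$, the symmetry $S\mapsto-S$ and Lemma~\ref{lem:perc} now give
\[
\PP(S_k\ne S_0)=2\,\PP(S_0S_k<0)\le Ce^{-c\beta}.
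\]
By rotation invariance, the same bound holds for any two sites of equal parity. For even $k$, the equalities $S_k=S_0$ and $S_{k-1}=S_{-1}$ imply $s_k=s_0$. For odd $k$, the equalities $S_k=S_{-1}$ and $S_{k-1}=S_0$ imply $s_k=-s_0$. This proves the first assertion.

The integers $h_k=(S_k-S_0+3k)/2$, $1\le k<N$, are increasing. Their law has the form in Result~\ref{res:BKM}, with factors that are Gaussian weights or indicators of intervals. So for even $k$ the variable $(S_k-S_0)/2$ is log-concave, with an atom of mass at least $1-Ce^{-c\beta}$ at zero. Its mass at $j$ is therefore at most $(Ce^{-c\beta})^{|j|}$, and $\E(S_k-S_0)^2\le Ce^{-c\beta}$.

Finally, let $a_k=\cos(2\pi k/N)-\cos(2\pi(k+1)/N)$. These numbers add up to zero over the even sites and over the odd sites, and $\sum|a_k|\le4$. Hence
\[
2\sum_j\operatorname{Re}z_j=\sum_ka_kS_k=\sum_{k\text{ even}}a_k(S_k-S_0)+\sum_{k\text{ odd}}a_k(S_k-S_1).
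\]
The second assertion follows from the triangle inequality in $L^2$.
\end{proof}

\section{Additional remarks and open questions}

\begin{enumerate}
\item[(i)] Theorem~\ref{thm:kerov} concerns the mixtures $M^{(\alpha,\beta)}$. We have not proved the analogue for partitions of a fixed size, where one expects the same limit for $p_2,p_3,\dots$ It would follow from a joint local limit theorem in $|\lambda|$.

\item[(ii)] Theorem~\ref{thm:clt} is centered at the exact mean. By Proposition~\ref{prop:rigid} and Step 1 of the proof, this mean is within $O(\log N)$ of $N\int F\rho$. The constants $c_D(g)$ suggest that the correction is governed by the free energy of the homogeneous gas as a function of its density. How regular is that function?

\item[(iii)] At which $\beta$ does the transition of Theorem~\ref{thm:crystal} occur? Does every rational density crystallize at low enough temperature?

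\item[(iv)] Our argument uses denominators up to a power of $\log N$. Reaching a power of $N$ would be a natural route to mesoscopic statistics, and to the fluctuations of individual rows in the bulk.
\end{enumerate}

\begin{thebibliography}{99}

\bibitem{ACCN88} M. Aizenman, J. T. Chayes, L. Chayes and C. M. Newman. Discontinuity of the magnetization in one-dimensional $1/|x-y|^2$ Ising and Potts models. \emph{J. Stat. Phys.} 50, 1988.

\bibitem{BKM} J. Baslingker, M. Krishnapur and M. Madiman. Log-concavity in one-dimensional Coulomb gases and related ensembles. arXiv:2412.15116.

\bibitem{BGG17} A. Borodin, V. Gorin and A. Guionnet. Gaussian asymptotics of discrete $\beta$-ensembles. \emph{Publ. Math. IH\'ES} 125, 2017.

\bibitem{BoGG26} G. Borot, V. Gorin and A. Guionnet. Macroscopic asymptotics in discrete beta-ensembles and random tilings. arXiv:2601.16377.

\bibitem{BD17} J. Breuer and M. Duits. Central limit theorems for biorthogonal ensembles and asymptotics of recurrence coefficients. \emph{J. Amer. Math. Soc.} 30, 2017.

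\bibitem{Che08} W. Y. C. Chen. Log-concavity and $q$-log-convexity conjectures on the longest increasing subsequences of permutations. arXiv:0806.3392.

\bibitem{DF16} M. Do{\l}\k{e}ga and V. F\'eray. Gaussian fluctuations of Young diagrams and structure constants of Jack characters. \emph{Duke Math. J.} 165, 2016.

\bibitem{DGT24} H. Duminil-Copin, C. Garban and V. Tassion. Long-range models in 1D revisited. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 60, 2024.

\bibitem{Fer08} D. F\'eral. On large deviations for the spectral measure of discrete Coulomb gas. In \emph{S\'eminaire de Probabilit\'es XLI}, Springer, 2008.

\bibitem{FZ91} J. Fr\"ohlich and B. Zegarlinski. The phase transition in the discrete Gaussian chain with $1/r^2$ interaction energy. \emph{J. Stat. Phys.} 63, 1991.

\bibitem{GH19} A. Guionnet and J. Huang. Rigidity and edge universality of discrete $\beta$-ensembles. \emph{Comm. Pure Appl. Math.} 72, 2019.

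\bibitem{IO02} V. Ivanov and G. Olshanski. Kerov's central limit theorem for the Plancherel measure on Young diagrams. In \emph{Symmetric Functions 2001}, Kluwer, 2002.

\bibitem{Joh88} K. Johansson. On Szeg\H{o}'s asymptotic formula for Toeplitz determinants and generalizations. \emph{Bull. Sci. Math.} 112, 1988.

\bibitem{Joh98} K. Johansson. On fluctuations of eigenvalues of random Hermitian matrices. \emph{Duke Math. J.} 91, 1998.

\bibitem{Joh00} K. Johansson. Shape fluctuations and random matrices. \emph{Comm. Math. Phys.} 209, 2000.

\bibitem{Ker93} S. Kerov. Gaussian limit for the Plancherel measure of the symmetric group. \emph{C. R. Acad. Sci. Paris} 316, 1993.

\bibitem{LS18} T. Lebl\'e and S. Serfaty. Fluctuations of two dimensional Coulomb gases. \emph{Geom. Funct. Anal.} 28, 2018.

\bibitem{Li26} Y. Li. Log-concavity of longest increasing subsequence. arXiv:2610.36483.

\bibitem{LS77} B. F. Logan and L. A. Shepp. A variational problem for random Young tableaux. \emph{Adv. Math.} 26, 1977.

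\bibitem{Mel11} P.-L. M\'eliot. Kerov's central limit theorem for Schur--Weyl and Gelfand measures. In \emph{Proceedings of FPSAC 2011}.

\bibitem{Mun94} D. Mundici. A constructive proof of McNaughton's theorem in infinite-valued logic. \emph{J. Symbolic Logic} 59, 1994.

\bibitem{NS99} O. Narayan and B. S. Shastry. The 2D Coulomb gas on a 1D lattice. \emph{J. Phys. A} 32, 1999.

\bibitem{NS86} C. M. Newman and L. S. Schulman. One dimensional $1/|j-i|^s$ percolation models: the existence of a transition for $s\le2$. \emph{Comm. Math. Phys.} 104, 1986.

\bibitem{She05} S. Sheffield. Random surfaces. \emph{Ast\'erisque} 304, 2005.

\bibitem{Tho25} E. Thoma. A maximum principle for the Coulomb gas: microscopic density bounds, confinement estimates, and high temperature limits. arXiv:2501.02733.

\bibitem{VK77} A. M. Vershik and S. V. Kerov. Asymptotics of the Plancherel measure of the symmetric group and the limiting form of Young tableaux. \emph{Soviet Math. Dokl.} 18, 1977.

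\bibitem{Wid63} B. Widom. Some topics in the theory of fluids. \emph{J. Chem. Phys.} 39, 1963.

\bibitem{Xia26} E. X. W. Xia. On Chen's conjecture for the log-concavity of the longest increasing subsequence distribution. arXiv:2610.18235.

\end{thebibliography}
\end{document}
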